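\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\medskip\textit{#1}}

\title{Generic failure of the hydrodynamic limit for a polyconvex vector-valued $\nabla\varphi$-model}
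\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Funaki and Spohn proved that the Langevin dynamics of a uniformly convex $\nabla\varphi$-model has a deterministic hydrodynamic limit. We show that this is false for vector-valued fields once convexity is weakened to polyconvexity, the standard assumption of nonlinear elasticity. In every dimension $d\geq3$, we construct a smooth, uniformly polyconvex potential, quadratic outside a compact set, for which the law of large numbers fails for an open and dense set of initial profiles in $L^2$. For a generic profile, no limit law of the rescaled dynamics has an atom. The macroscopic evolution creates a singularity, at which the thermal noise of a bounded number of sites is amplified to macroscopic size in finite time.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

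This article is concerned with the $\nabla\varphi$-model for fields with $m$ components. A configuration is a map $\varphi$ from a box or a torus of $\Z^d$ to $\R^m$, and it is given the Gibbs weight
\begin{equation*}
\exp\Big(-\sum_x V(\nabla\varphi(x))\Big),\qquad \nabla\varphi(x):=\big(\varphi(x+e_i)-\varphi(x)\big)_{1\leq i\leq d}\in\R^{m\times d}.
\end{equation*}
For $m=1$ the field describes an interface. For $m\geq2$ it is a model for the displacements of the atoms of a solid. Convexity is too restrictive for solids, and since the work of Ball~\cite{Ball} it is usually replaced by polyconvexity. We say that a potential $V\in C^\infty(\R^{m\times d})$ satisfies \emph{Assumption~(P)} if:
\begin{itemize}
\item $V$ is equal to a positive definite quadratic form outside a compact set;
\item $V$ is uniformly polyconvex: for some $c>0$, $V(p)-c|p|^2$ is a convex function of $p$ and of its $2\times2$ minors.
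\end{itemize}
For $m=1$, the second condition is uniform convexity.

We study the associated Langevin dynamics in the diffusive scaling. Let $\T:=\R^d/\Z^d$ and, for $\ep^{-1}\in\mathbb N$, let $\T^\ep:=\ep\Z^d/\Z^d$. Functions on $\T^\ep$ are identified with piecewise constant functions on $\T$. The rescaled field $u^\ep(t,x)=\ep\varphi(t/\ep^2,x/\ep)$ solves
\begin{equation}\label{eq:SDE}
\left\{\begin{aligned}
du^\ep(t,x)&=\nabla^\ep\cdot DV(\nabla^\ep u^\ep)(t,x)\,dt+\sqrt2\,dB_t(x)&&\text{for }(t,x)\in(0,\infty)\times\T^\ep,\\
u^\ep(0,x)&=f^\ep(x)&&\text{for }x\in\T^\ep.
\end{aligned}\right.
\end{equation}
Here the $B(x)$ are independent standard Brownian motions in $\R^m$, the gradient $\nabla^\ep$ is made of forward difference quotients, the divergence $\nabla^\ep\cdot$ of backward ones, and $f^\ep$ is deterministic.

For uniformly convex scalar models, Funaki and Spohn~\cite{FS} proved that, whenever $f^\ep$ converges in $L^2(\T)$, the process $u^\ep$ converges to the solution of $\partial_t\bar u=\nabla\cdot D\bar\sigma(\nabla\bar u)$, where $\bar\sigma$ is the surface tension. Dario~\cite{D} showed that the convexity of the potential may degenerate on a compact set. This raises the question of how general the phenomenon is. Whatever the limiting equation may be, the basic assertion of hydrodynamics is a law of large numbers: the noise, whose contribution to a macroscopic average in~\eqref{eq:SDE} is of order $\ep^{d/2}$, should disappear in the limit. Our main result is that this assertion can fail under Assumption~(P), and that it can fail for most initial profiles.

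\begin{theorem}[Generic failure of the hydrodynamic limit]\label{thm:main}
Let $d\geq3$ and $m=d(d+5)/2$. There is a potential $V$ satisfying Assumption~(P) with the following property. For every $T>0$ and $\alpha>0$, there is an open and dense set $\mathcal O_{T,\alpha}\subseteq L^2(\T;\R^m)$ such that, for each $f\in\mathcal O_{T,\alpha}$, there is $\delta>0$ for which
\begin{equation}\label{eq:main}
\limsup_{\ep\to0}\ \sup_{\bar u}\ \PP\Big[\|u^\ep-\bar u\|_{L^2((0,T)\times\T)}\leq\delta\Big]\leq\alpha
\end{equation}
whenever $f^\ep\to f$ in $L^2(\T;\R^m)$. The supremum is over all $\bar u\in L^2((0,T)\times\T;\R^m)$.
\end{theorem}

\begin{corollary}[The limit laws have no atoms]\label{cor:main}
Let $V$ be as in Theorem~\ref{thm:main} and let $T>0$. If $f^\ep\to f$ in $L^2(\T;\R^m)$, then the laws of $u^\ep$ are tight in $L^2((0,T)\times\T;\R^m)$. For $f$ in a dense $G_\delta$ set, none of their limit points has an atom.
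\end{corollary}

\begin{remark}
Some comments are in order.
\begin{itemize}
\item Since $\mathcal O_{T,\alpha}$ is open and dense, it contains an $L^2$-dense family of $C^\infty$ profiles. For these one may take $f^\ep=f$ on $\T^\ep$, as in~\cite{D}.
\item The inequality~\eqref{eq:main} rules out convergence to a deterministic limit along any subsequence. It also rules out concentration around a profile depending on $\ep$.
\item No symmetry or fine tuning is involved. The proof of~\eqref{eq:main} is unchanged if one adds to $V$ any $V'\in C_c^\infty$ with $|DV'|\leq1$, or if one lowers the temperature to any fixed positive value.
\item Some lack of convexity is necessary, for every $m$. If $V$ is convex, the drift in~\eqref{eq:SDE} is a contraction in $L^2$, and the Gaussian Poincar\'e inequality shows that linear observables have variance $O(\ep^d)$. In our example, a linear observable has a variance bounded away from zero (Proposition~\ref{prop:toss}).
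\item The potential is built for the purpose. It is not frame indifferent, and we have not tried to minimize $m$. The result says nothing about $d=2$ or $m=1$, and we do not prove that the limit law is unique.
\end{itemize}
\end{remark}

\subsection{Related works}

The proof of~\cite{FS} builds on the entropy method of Guo, Papanicolaou and Varadhan~\cite{GPV}. The result was extended to Dirichlet boundary conditions by Nishikawa~\cite{Ni}, quantified by Armstrong and Dario~\cite{AD}, and extended to degenerate convex potentials in~\cite{D}. Deuschel, Nishikawa and Vignaud~\cite{DNV} treated a class of non-convex scalar potentials. The limit is deterministic in all these works. At equilibrium, non-convex scalar models may have several phases~\cite{BK}, but a large class of them still has Gaussian fluctuations~\cite{BCS}. For vector-valued fields, Koteck\'y and Luckhaus~\cite{KL} proved a large deviation principle with a quasiconvex free energy, and Adams, Buchholz, Koteck\'y and M\"uller~\cite{ABKM} analysed this free energy at low temperature and small strain.

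On the deterministic side, gradient flows of quasiconvex or polyconvex integrals can have many weak solutions. This was shown by M\"uller, Rieger and \v Sver\'ak~\cite{MRS}, Yan~\cite{Y}, and Guo, Kim and Yan~\cite{GKY}. Their solutions are obtained by convex integration, which does not indicate whether a microscopic dynamics follows them.

The persistence of randomness in a limit where the noise formally vanishes is called \emph{spontaneous stochasticity}. The idea goes back to Lorenz~\cite{Lo}, and Bafico and Baldi~\cite{BB} established the phenomenon for singular ordinary differential equations. Mailybaev~\cite{M} observed it after blow-up in shell models, and Mailybaev and Raibekas~\cite{MR} studied it in discrete multiscale models. Bandak, Mailybaev, Eyink and Goldenfeld~\cite{BMEG} argued that thermal noise suffices to trigger it in turbulence. We do not know of an earlier proof of it for the diffusive limit of a reversible, translation-invariant lattice system with short-range interaction at a fixed temperature.

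\subsection{Sketch of proof}

\subsubsection{Thermal noise as an error term}

As in~\cite{CDS,AD,D}, we regard~\eqref{eq:SDE} as a nonlinear parabolic equation with a random forcing. At low temperature, the forcing amounts to an error in the flux which is small in mean square on every scale much larger than $\ep$. This error does not tend to zero with $\ep$. We do not homogenize it, and the surface tension never appears. Instead, we use self-similar solutions which are stable enough to absorb a small error at each of the $O(|\ln\ep|)$ scales.

\subsubsection{A compass, a clock and a coin}

The field has three blocks $(v,y,w)$. Each block drives the following ones and is almost unaffected by them. The idea of assembling an equation from simple gates is borrowed from Tao~\cite{T}.
\begin{itemize}
\item The \emph{compass} $v$ stays close to a translate of the singular map $x\otimes x/|x|$ of Ne\v cas~\cite{Ne}. We make this map stationary by the null Lagrangian method of \v Sver\'ak and Yan~\cite{SY}, and then stiffen the energy to make it stable. From $\nabla v$, the other blocks can read the direction of the singular point. This allows them to imitate scalar reaction-diffusion equations, although their energies only depend on gradients.
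\item The \emph{clock} $y$ follows a self-similar solution which collapses at a time $t_*$. Its profile has the form of Weinkove's Yang--Mills soliton~\cite{W}. From $\nabla y$, one can read whether $t_*$ has passed.
\item The \emph{coin} $w$ is kept near zero before $t_*$. After $t_*$, its equation has two stable expanding solutions $\pm w_+$ issued from zero. Non-uniqueness of this type is known for the harmonic map flow~\cite{GGM}.
\end{itemize}
The three equations are introduced in Section~\ref{sec:model}, and their linear stability is proved in Section~\ref{sec:linear}. They are assembled into a potential in Section~\ref{sec:potential}.

\subsubsection{Down to the lattice and back}

In Section~\ref{sec:onestep} we prove two one-step estimates. Before $t_*$, closeness in $L^2$ to the collapsing solution passes from one scale to a smaller one. After $t_*$, closeness to $w_+$ passes from one scale to a larger one. In Section~\ref{sec:proof} we iterate the first estimate down to a large multiple of $\ep$. At this scale the noise can start either of $\pm w_+$ at a bounded cost, and the second estimate carries the choice back to the macroscopic scale. Finally, the collapsing solution can be inserted in an arbitrarily small ball of any profile, which gives density.

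\subsection{Convention for constants}

The letters $C$ and $c$ denote positive constants whose values may change between occurrences. They depend on $d$ and on the parameters which have already been fixed, but never on $\ep$. The parameters of the potential are fixed in the order $\Gamma,\Lambda,K,K',\tau,\lambda$. We write $o_\sigma(1)$ for a quantity which tends to zero with $\sigma$ when the previously chosen parameters are fixed.

\section{Preliminary results and notation}

\subsection{Notation}

For $x\in\R^d$ we write $r=|x|$ and $\nu=x/|x|$, and we let $P=P_\nu:=I-\nu\otimes\nu$. The ball of radius $R$ is $\mathbb B_R$, and $\Delta_n:=\partial_r^2+\frac{n-1}r\partial_r$ is the radial Laplacian of $\R^n$. Cutoff functions are smooth and take values in $[0,1]$.

A \emph{lattice function} of mesh $\ep$ is a function on $\R^d$ which is constant on the cells of a translate of $\ep\Z^d$. Functions on $\T$ are extended periodically. The operators $\nabla^\ep$ and $\nabla^\ep\cdot$ act on all functions on $\R^d$, and for $\ep=0$ they are the usual gradient and divergence.

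The \emph{rescaling} of $u$ at $(t_0,x_0,\ell)$ is the function $\ell^{-1}u(t_0+\ell^2t,x_0+\ell x)$. It transforms~\eqref{eq:SDE} into the same equation with mesh $\ep/\ell$ and period $1/\ell$. The corresponding norms are
\begin{equation*}
\|h\|_\ell^2:=\ell^{-d-2}\int_{\R^d}|h(x)|^2e^{-|x|/\ell}\,dx.
\end{equation*}
For $\ell'\leq\ell$ and $|x_0|\leq\ell$, they satisfy
\begin{equation}\label{eq:compare}
\|h(x_0+\cdot)\|_{\ell'}\leq2(\ell/\ell')^{(d+2)/2}\|h\|_\ell.
\end{equation}
Solutions of parabolic equations are always taken in the energy class of the weight under consideration.

\subsection{A quadratic form}

For a unit vector $\nu$ and $F\in\R^{d\times d}$, we set
\begin{equation*}
\psi_\nu(F):=\frac{\tr(FP_\nu)}{d-1},\qquad\dev_\nu F:=FP_\nu-\psi_\nu(F)P_\nu,\qquad N_\nu(F):=|\dev_\nu F|^2-\psi_\nu(F)^2.
\end{equation*}
The map $\dev_\nu$ is an orthogonal projection, and $\psi_\nu(F)^2\leq|F|^2/2$. The form $N_\nu$ is the only source of non-convexity in the construction.

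\begin{lemma}\label{lem:N}
Let $\nu$ be a fixed unit vector.
\begin{itemize}
\item[(i)] There is a linear combination $Q_\nu$ of $2\times2$ minors such that $N_\nu+Q_\nu\geq0$.
\item[(ii)] For $\ep\geq0$ and $h\in L^2(\R^d;\R^d)$ with $\nabla^\ep h\in L^2$, one has $\int N_\nu(\nabla^\ep h)\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take
\begin{equation*}
Q_\nu(F):=\frac{(\tr PFP)^2-\tr((PFP)^2)}{(d-1)(d-2)}=\psi_\nu(F)^2-\frac{\tr((P\dev_\nu F)^2)}{(d-1)(d-2)}.
\end{equation*}
For (ii), by Plancherel's theorem it suffices to show that $|\psi_\nu(F)|\leq|\dev_\nu F|$ for complex matrices $F=b\otimes\xi$. Since $d\geq3$, there is a unit vector $X\in\mathbb C^d$ with $\sum\nu_iX_i=\sum\xi_iX_i=0$. Then $(\dev_\nu F)X=-\psi_\nu(F)X$, which gives the inequality.
\end{proof}

\subsection{Energy estimate}

Given $M\geq1$ and $L>0$, we call a function $\zeta(t,x)$ \emph{$(M,L)$-admissible} if it takes values in $[0,M]$, is $ML$-Lipschitz in $x$, and vanishes for $r\leq1/(ML)$. From now on $N_\nu$ is evaluated at $\nu=x/|x|$, unless stated otherwise. For fields which are not $\R^d$-valued, we take $\zeta=0$.

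\begin{lemma}[Weighted energy estimate]\label{lem:energy}
Let $0\leq\ep\leq1/L$, let $I=[t_0,t_1]$ have length at most $ML^{-2}$, and let $\eta>0$ be such that $\ln\eta$ is $L$-Lipschitz on $\R^d$. Assume that $\partial_th=\nabla^\ep\cdot(J+E)+E_0$ in $I\times\R^d$, where
\begin{equation*}
|J|\leq M|\nabla^\ep h|\quad\text{and}\quad J\cdot\nabla^\ep h\geq M^{-1}|\nabla^\ep h|^2+\zeta N_\nu(\nabla^\ep h)
\end{equation*}
for an $(M,L)$-admissible $\zeta$. Then, with $C=C(d,M)$,
\begin{equation*}
\sup_I\int\eta|h|^2+\int_I\!\int\eta|\nabla^\ep h|^2\leq C\int\eta|h(t_0)|^2+C\int_I\!\int\eta\,(|E|^2+L^{-2}|E_0|^2).
\end{equation*}
\end{lemma}

\begin{proof}
By scaling we may assume that $L=1$. At each time, the quadratic form $\mathcal N_x:=\zeta(t,x)N_{x/|x|}$ is bounded and Lipschitz in $x$. Let $\chi\in C_c^\infty(\mathbb B_1)$ with $\int\chi^2=1$, let $\kappa\in(0,1)$, and set $\chi_z:=\kappa^{-d/2}\chi((\cdot-z)/\kappa)$. By Lemma~\ref{lem:N},
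\begin{equation*}
\int\eta(z)\int\mathcal N_z\big(\nabla^\ep(\chi_zh)\big)\,dx\,dz\geq0.
\end{equation*}
We have $\nabla_i^\ep(\chi_zh)=\chi_z\nabla^\ep_ih+h(\cdot+\ep e_i)\nabla^\ep_i\chi_z$, together with
\begin{equation*}
\int\eta(z)\chi_z(x)^2\mathcal N_z\,dz=\eta(x)(\mathcal N_x+O(\kappa)),\qquad\int\eta(z)|\nabla^\ep\chi_z(x)|^2dz\leq C\kappa^{-2}\eta(x).
\end{equation*}
Young's inequality thus gives
\begin{equation*}
\int\eta\,\mathcal N_x(\nabla^\ep h)\geq-C\kappa\int\eta|\nabla^\ep h|^2-C\kappa^{-3}\int\eta|h|^2.
\end{equation*}
We choose $\kappa$ with $C\kappa\leq1/(2M)$, test the equation with $\eta h$, use $|\nabla^\ep\eta|\leq C\eta$, and apply Gr\"onwall's lemma.
\end{proof}

\subsection{Approximate solutions}

A \emph{flux} is a measurable matrix-valued map $\ba(t,x,F)$ such that $\ba(t,x,0)$, $D_F\ba$ and $D_F^2\ba$ are bounded. We often omit the variables $(t,x)$.

\begin{definition}\label{def:sol}
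Let $\ba$ be a flux and $I=[t_0,t_1]$.
\begin{itemize}
\item A time-dependent lattice function $u$ of mesh $\ep$ is a \emph{$\sigma$-solution} for $\ba$ on $I$ if $\ep\leq\sigma$ and there are a function $z$ on the same lattice and a field $E$ such that
\begin{equation*}
\partial_t(u-z)=\nabla^\ep\cdot(\ba(\nabla^\ep u)+E),\qquad\sup_I\|z\|_1^2+\int_I\big(\|\nabla^\ep z\|_1^2+\|E\|_1^2\big)\leq\sigma^2.
\end{equation*}
\item A continuous weak solution $u_*$ of $\partial_tu_*=\nabla\cdot\ba(\nabla u_*)$ on $I$ is a \emph{reference solution} if $\nabla u_*$ is bounded and, for some $M$ and some $(M,1)$-admissible $\zeta$,
\begin{equation}\label{eq:mono}
\big(\ba(\nabla u_*+G)-\ba(\nabla u_*)\big)\cdot G\geq M^{-1}|G|^2+\zeta N_\nu(G)\quad\text{for all }G.
\end{equation}
\end{itemize}
\end{definition}

The second part of the next proposition is a version of the blow-up argument of partial regularity theory~\cite{E}.

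\begin{proposition}[Stability and linearization]\label{prop:lin}
Let $u_*$ be a reference solution for $\ba$ on $I=[t_0,t_1]$.
\begin{itemize}
\item[(i)] If $u$ is a $\sigma$-solution for $\ba+\mathcal E$, where $\mathcal E=\mathcal E(t,x)$, then
\begin{equation*}
\sup_I\|u-u_*\|_1^2+\int_I\|\nabla^\ep u-\nabla u_*\|_1^2\leq C\|(u-u_*)(t_0)\|_1^2+C\int_I\|\mathcal E\|_1^2+o_\sigma(1).
\end{equation*}
\item[(ii)] Let $t'\in(t_0,t_1)$, $\ell\in(0,1)$ and $\kappa>0$. For every sufficiently small $\delta>0$, there is $\sigma>0$ such that the following holds. If $u$ is a $\sigma$-solution for $\ba$ with $\|(u-u_*)(t_0)\|_1\leq\delta$, then there is a solution of $\partial_th=\nabla\cdot(D_F\ba(\nabla u_*)\nabla h)$ with $\|h(t_0)\|_1\leq1$ and
\begin{equation*}
\|(u-u_*-\delta h)(t_1)\|_\ell\leq\kappa\delta.
\end{equation*}
Moreover, the subset of $[t',t_1]\times\mathbb B_1$ where $|\nabla^\ep u-\nabla u_*|\geq1$ has measure at most $\kappa\delta^2$.
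\end{itemize}
\end{proposition}

\begin{proof}
\textit{Step 1. Proof of (i).} Let $S_\ep g(x)$ be the average of $g$ over $x+[-\ep,0]^d$. Then $S_\ep\nabla\cdot J=\nabla^\ep\cdot S'_\ep J$, where $S'_\ep$ averages the $i$-th column of $J$ over the $d-1$ other coordinates. These averages converge strongly to the identity in our weighted spaces. Since $\ba$ is Lipschitz in $F$, the function $\tilde h:=u-z-S_\ep u_*$ solves
\begin{equation}\label{eq:diff}
\partial_t\tilde h=\nabla^\ep\cdot\big(\ba(\nabla u_*+\nabla^\ep\tilde h)-\ba(\nabla u_*)+\mathcal E+E'\big),\qquad\int_I\|E'\|_1^2=o_\sigma(1).
\end{equation}
Lemma~\ref{lem:energy} now gives (i).

\step{Step 2. Weak convergence.} Suppose that (ii) fails. We then have counterexamples $u_n$ with $\delta_n\to0$, and with $\sigma_n$ as small as we wish in terms of $\delta_n$. The functions $h_n:=\tilde h_n/\delta_n$ solve
\begin{equation*}
\partial_th_n=\nabla^{\ep_n}\cdot(\ba_n(\nabla^{\ep_n}h_n)+E_n),\qquad\ba_n(G):=\delta_n^{-1}\big(\ba(\nabla u_*+\delta_nG)-\ba(\nabla u_*)\big),
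\end{equation*}
and we may assume that $\int_I\|E_n\|_1^2\to0$, $\limsup\|h_n(t_0)\|_1\leq1$ and $\ep_n/\delta_n\to0$. By Lemma~\ref{lem:energy}, $\sup_I\|h_n\|_1^2+\int_I\|\nabla^{\ep_n}h_n\|_1^2$ is bounded.

The functions $S_{\ep_n}h_n$ are therefore bounded in $L^2H^1_{\rm loc}$, and their time derivatives are bounded in $L^2H^{-1}_{\rm loc}$. Since $u_n-z_n$ is a lattice function and $u_*$ is Lipschitz in $x$, we also have $h_n-S_{\ep_n}h_n=O(\ep_n/\delta_n)$ in $L^2_{\rm loc}$. By the Aubin--Lions lemma and because $\ell<1$, there is $h$ such that $\int_I\|h_n-h\|_\ell^2\to0$ along a subsequence. Writing $A:=D_F\ba(\nabla u_*)$, we have $|\ba_n(G)-AG|\leq C\delta_n|G|^2$. Hence $h$ solves the linearized equation, with $\|h(t_0)\|_1\leq1$.

\step{Step 3. Strong convergence.} Let $g_n:=h_n-S_{\ep_n}h$. Along a further subsequence, $\|g_n(t'')\|_\ell\to0$ for some $t''\in(t_0,t')$. Moreover $\partial_tg_n=\nabla^{\ep_n}\cdot(\ba_n(\nabla^{\ep_n}g_n)+E_n')$, where $E'_n$ is, up to terms which tend to zero,
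\begin{equation*}
\ba_n(\nabla^{\ep_n}g_n+\nabla h)-\ba_n(\nabla^{\ep_n}g_n)-A\nabla h.
\end{equation*}
This is bounded by $C|\nabla h|\min\big(1,\delta_n(|\nabla^{\ep_n}g_n|+|\nabla h|)\big)$. The last factor tends to zero in measure, so that $\int_I\|E_n'\|_\ell^2\to0$ by dominated convergence. Lemma~\ref{lem:energy} on $[t'',t_1]$ shows that $\|(h_n-h)(t_1)\|_\ell\to0$ and that $\delta_n^{-1}(\nabla^{\ep_n}u_n-\nabla u_*)\to\nabla h$ in $L^2([t',t_1]\times\mathbb B_1)$. By uniform integrability, the set where $|\nabla^{\ep_n}u_n-\nabla u_*|\geq1$ has measure $o(\delta_n^2)$. Both conclusions of (ii) thus hold for large $n$, a contradiction.
\end{proof}

\section{The compass, the clock and the coin}\label{sec:model}

In this section we introduce three energies and their self-similar solutions. The energies depend on a stiffness $K\geq0$, but the solutions do not.

\subsection{The compass}

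Let $v_*(x):=x\otimes x/|x|$. It takes values in the symmetric matrices, a space of dimension $d(d+1)/2$. Its gradient is
\begin{equation*}
F_{ijk}=\partial_k(v_*)_{ij}=\delta_{ik}\nu_j+\delta_{jk}\nu_i-\nu_i\nu_j\nu_k.
\end{equation*}
The linear map $\mathbf n(F):=d^{-1}(\sum_jF_{ijj})_{1\leq i\leq d}$ satisfies $\mathbf n(\nabla v_*)=\nu$. The range $\mathcal M$ of $\nabla v_*$ is thus an embedded sphere. By homogeneity, its tangent space $T_\nu\mathcal M$ at $\nabla v_*(\nu)$ is contained in $\{G:\sum_kG_{ijk}\nu_k=0\}$. We let $\Pi_\nu$ be the orthogonal projection on the orthogonal complement of $T_\nu\mathcal M$ in this subspace.

\begin{proposition}[Energy of the compass]\label{prop:compass}
For each $K\geq0$, there is a smooth uniformly convex function $W^K$ with bounded Hessian such that
\begin{equation*}
\nabla\cdot DW^K(\nabla v_*)=0\ \text{ in }\R^d,\qquad D^2W^K(\nabla v_*)=D^2W^0(\nabla v_*)+K\Pi_\nu.
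\end{equation*}
\end{proposition}

\begin{proof}
The first two steps follow the method of~\cite{SY}.

\step{Step 1. A null Lagrangian.} Summing over repeated indices, let $\mathcal L(F,F'):=F_{ijj}F'_{ikk}-F_{ijk}F'_{ikj}$ and $\mathcal L(F):=\mathcal L(F,F)$. This is a sum of $2\times2$ minors, so $\nabla\cdot D\mathcal L(\nabla v_*)=0$. Let $F=\nabla v_*(\nu)$, $F'=\nabla v_*(\nu')$ and $s=\nu\cdot\nu'$. Then $F_{ijj}F'_{ikk}=d^2s$ and $F_{ijk}F'_{ikj}=(d-1)s+s^3$, and therefore
\begin{equation*}
\mathcal L(F-F')=2(1-s)(d^2-d-s-s^2)\geq(d-2)(d+1)|\nu-\nu'|^2.
\end{equation*}
For small $c>0$, the form $\tilde{\mathcal L}:=\mathcal L-c|\cdot|^2$ thus satisfies $\tilde{\mathcal L}(F-F')\geq c|F-F'|^2$ for all $F,F'\in\mathcal M$.

\step{Step 2. Convex extension.} The function
\begin{equation*}
g(F):=\max_{F'\in\mathcal M}\big(2\tilde{\mathcal L}(F,F')-\tilde{\mathcal L}(F')\big)=\tilde{\mathcal L}(F)-\min_{F'\in\mathcal M}\tilde{\mathcal L}(F-F')
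\end{equation*}
is convex and Lipschitz. For $F\in\mathcal M$, the minimum is attained only at $F'=F$ and is nondegenerate. By the implicit function theorem, $g$ is smooth in a neighborhood of $\mathcal M$, and $Dg=D\tilde{\mathcal L}$ on $\mathcal M$. Let $\zeta$ be a cutoff supported in this neighborhood and equal to $1$ near $\mathcal M$, and let $g_\kappa$ be the mollification of $g$ at scale $\kappa$. Since $\zeta(g-g_\kappa)\to0$ in $C^2$, the function $W^0:=g_\kappa+\zeta(g-g_\kappa)+c|\cdot|^2$ is uniformly convex for small $\kappa$. It satisfies $DW^0=D\mathcal L$ on $\mathcal M$.

\step{Step 3. Stiffening.} Let $R$ be a smooth compactly supported map which, near $\mathcal M$, is given by $R(F)=\Pi_\nu(F-\nabla v_*(\nu))$, where $\nabla v_*(\nu)$ is the point of $\mathcal M$ closest to $F$. On $\mathcal M$ we have $R=0$ and $DR=\Pi_\nu$. For $K>0$, set
\begin{equation*}
W^K:=W^0+\mu\sqrt{\mu^2K^{-2}+|R|^2}.
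\end{equation*}
On $\mathcal M$, the added term has gradient $0$ and Hessian $K\Pi_\nu$. Its Hessian is everywhere at least $-C\mu$, so $W^K$ is uniformly convex if $\mu$ is small.
\end{proof}

\subsection{The clock and the coin}

Let $U\in C^\infty(\R)$ with $|U''|\leq\Lambda$. For $F\in\R^{d\times d}$, we define
\begin{equation*}
Y_U(\nu,F):=\tfrac12|F|^2+\tfrac{\Lambda+K}2|\dev_\nu F|^2+U(\psi_\nu(F)).
\end{equation*}
Note that
\begin{equation}\label{eq:convexY}
F\mapsto Y_U(\nu,F)-\tfrac12|F|^2-\tfrac\Lambda2N_\nu(F)\quad\text{is convex.}
\end{equation}
A radial field $h=\phi(t,r)x$ satisfies $\psi_\nu(\nabla h)=\phi$ and $\dev_\nu\nabla h=0$. Since $\nabla\cdot(k(r)P)=-(d-1)k(r)x/r^2$, the equation $\partial_th=\nabla\cdot D_FY_U(\nu,\nabla h)$ reduces to
\begin{equation}\label{eq:radial}
\partial_t\phi=\Delta_{d+2}\phi-r^{-2}U'(\phi).
\end{equation}
We use three choices of $U$. The constant $\Lambda$ is a common bound on their second derivatives.

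\subsubsection{The clock}

For $t<r^2$, let
\begin{equation*}
\phi_*(t,r):=\frac{r^2}{r^2-t},\qquad y_*(t,x):=\phi_*(t,r)\,x.
\end{equation*}
We have $r^2\partial_t\phi_*=\phi_*^2$ and $r\partial_r\phi_*=2\phi_*(1-\phi_*)$. Hence $\phi_*$ solves~\eqref{eq:radial} when $U'$ is the polynomial
\begin{equation*}
\pi(\phi):=2\phi(1-\phi)(d+2-4\phi)-\phi^2.
\end{equation*}
On $[0,1]$ we have $\pi(\phi)/\phi\geq-1$. Multiplying $\pi$ by a cutoff, we obtain a function $U_{\rm cl}$ with $U'_{\rm cl}\in C_c^\infty$, $U_{\rm cl}'=\pi$ near $[0,1]$, and $U'_{\rm cl}(\phi)/\phi\geq-3/2$ everywhere. As $U_{\rm cl}'''$ is bounded and $U_{\rm cl}''(0)=2d+4$, there is $\phi_1>0$ such that, for $\phi\in[0,\phi_1]$ and $a\in\R$,
\begin{equation}\label{eq:core}
U_{\rm cl}''(\phi)\geq0,\qquad\big(U'_{\rm cl}(\phi+a)-U'_{\rm cl}(\phi)\big)a\geq-\tfrac74a^2.
\end{equation}
We write $Y_{\rm cl}:=Y_{U_{\rm cl}}$. The time can be read from the clock through the identity $1-1/\phi_*=t/r^2$.

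\subsubsection{The coin}

Fix a smooth, even, convex function $\Phi$ with $\Phi(a)=|a|$ for $|a|\geq1$, and a nonzero cutoff $\omega\in C_c^\infty((1,4))$. Let $Y_0$ and $Y_1$ be the energies associated with
\begin{equation*}
U_0(\phi):=(d+2)\phi^2,\qquad U_1:=U_0-\Gamma\Phi.
\end{equation*}
We denote the time of the coin by $s$, and we consider the equation
\begin{equation}\label{eq:chi}
\partial_s\chi=\Delta_{d+2}\chi-r^{-2}\big((2d+4)\chi-\Gamma\omega(s/r^2)\big),\qquad\chi=0\ \text{ for }s\leq0.
\end{equation}
For $b=\chi/r^2$, this is the heat equation $\partial_sb=\Delta_{d+6}b+\Gamma r^{-4}\omega(s/r^2)$, which we solve by Duhamel's formula. The solution has the form $\chi=\Gamma\chi_1(r/\sqrt s)$ for $s>0$. The profile $\chi_1$ is smooth and positive on $(0,\infty)$, and $\chi_1,\chi_1'$ have Gaussian decay. We fix $\Gamma$ so large that $\chi\geq2$ wherever $\omega(s/r^2)\neq0$, and we set
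\begin{equation*}
w_+(s,x):=\chi(s,r)\,x.
\end{equation*}
The functions $v_*$, $y_*$ and $w_+$ are invariant under the rescalings at $(0,0,\ell)$. Their gradients are bounded; for $y_*$, this holds on the set $\{0\leq\phi_*\leq2\}$.

\section{Linear stability of the collapse}\label{sec:linear}

For $t<0$, we linearize the equations associated with $W^K$, $Y_{\rm cl}$ and $Y_0$ at $v_*$, $y_*$ and $0$ respectively. We obtain three equations of the form
\begin{equation}\label{eq:linear}
\partial_th=\nabla\cdot\big((A+K\Pi)\nabla h\big).
\end{equation}
Each has a finite-dimensional space $\mathcal S$ of solutions, generated by the constants and by translations:
\begin{itemize}
\item \emph{Compass:} $A=D^2W^0(\nabla v_*)$, $\Pi=\Pi_\nu$ and $\mathcal S=\{c+b\cdot\nabla v_*\}$.
\item \emph{Clock:} $G\cdot AG=|G|^2+\Lambda|\dev_\nu G|^2+U''_{\rm cl}(\phi_*)\psi_\nu(G)^2$, $\Pi=\dev_\nu$ and $\mathcal S=\{c+b\,\partial_ty_*\}$.
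\item \emph{Coin:} $G\cdot AG=|G|^2+\Lambda|\dev_\nu G|^2+(2d+4)\psi_\nu(G)^2$, $\Pi=\dev_\nu$ and $\mathcal S=\{c\}$.
\end{itemize}
The elements of $\mathcal S$ satisfy $\Pi\nabla h=0$ and solve~\eqref{eq:linear} for every $K$. For the compass, this uses that $\nabla v_*\in H^1_{\rm loc}$ when $d\geq3$. The equations and the spaces $\mathcal S$ are invariant under rescaling. The next proposition states that all the other perturbations become negligible at small scales.

\begin{proposition}[Linear stability]\label{prop:stab}
If $K$ is large enough, there is a function $\varpi$ with $\varpi(\theta)\to0$ as $\theta\to0$ such that, in each of the three cases, every solution of~\eqref{eq:linear} on $[-1,-\theta^2]$ satisfies
\begin{equation*}
\inf_{S\in\mathcal S}\|(h-S)(-\theta^2)\|_{2\theta}\leq\varpi(\theta)\|h(-1)\|_1.
\end{equation*}
For the coin, this remains true with the same $K$ if the right-hand side of~\eqref{eq:linear} is divided by $\tau\in(0,1)$. The function $\varpi$ then depends on $\tau$.
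\end{proposition}

\begin{proof}
We analyse the limit $K=\infty$ and then argue by compactness. We assume that $\theta\leq1/4$.

\step{Step 1. An energy estimate uniform in $K$.} The matrix $A$ satisfies the assumption of Lemma~\ref{lem:energy}. For the clock, this is because $G\cdot AG\geq|G|^2+\Lambda N_\nu(G)$ everywhere, while $G\cdot AG\geq|G|^2$ for $r^2\leq\phi_1|t|$ by~\eqref{eq:core}. The projection $\Pi$ does not involve radial derivatives, so $\Pi\nabla(\eta h)=\eta\Pi\nabla h$ for radial $\eta$. The proof of Lemma~\ref{lem:energy} therefore gives, for $-2\leq t_0<t_1<0$,
\begin{equation}\label{eq:unif}
\sup_{[t_0,t_1]}\|h\|_1^2+\int_{t_0}^{t_1}\big(\|\nabla h\|_1^2+K\|\Pi\nabla h\|_1^2\big)\leq C(t_1)\|h(t_0)\|_1^2.
\end{equation}
The constant does not depend on $K$. For the compass and the coin, it does not depend on $t_1$ either.

\step{Step 2. The limit $K\to\infty$.} Let $h_n$ be solutions on $[-1,-\theta^2]$ with $K_n\to\infty$ and $\|h_n(-1)\|_1\leq1$. We integrate the equation over $[t,t+a]$ and test it with $e^{-r}(h_n(t+a)-h_n(t))$. The Cauchy--Schwarz inequality and~\eqref{eq:unif} yield $\int\|h_n(t+a)-h_n(t)\|_1^2\,dt\leq C(\theta)a$. By the Kolmogorov--Riesz theorem, there is $h$ with $\int\|h_n-h\|_\theta^2\,dt\to0$ along a subsequence. We call such an $h$ a \emph{limit solution}. It inherits the bounds~\eqref{eq:unif} and satisfies $\Pi\nabla h=0$. Moreover, the equation $\partial_th=\nabla\cdot(A\nabla h)$ holds against all test functions $\varphi$ with $\Pi\nabla\varphi=0$.

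In Steps 3 to 6, we show that for every limit solution there is $S\in\mathcal S$ such that
\begin{equation}\label{eq:limitdecay}
\sup_{t\in[-2\theta^2,-\theta^2]}\|(h-S)(t)\|_\theta\leq C\theta^c,
\end{equation}
with $C$ and $c$ independent of $\theta$ and $h$.

\step{Step 3. Rigidity on spheres.} We solve the constraint $\Pi\nabla h=0$ on the unit sphere, in the sense of distributions. Since the sphere has dimension at least two, a scalar $1$-form $\beta$ with $\beta\wedge d\nu=0$ vanishes.

For the clock and the coin, the constraint reads $dh=\phi\,d\nu$ for a scalar function $\phi$. Then $d\phi\wedge d\nu=0$, so $\phi$ is constant and $h=c+\phi\nu$.

For the compass, the constraint reads $dh=\sum_k\xi_k\,d(\partial_kv_*)$ for a tangent vector field $\xi$. Hence $\sum_kd\xi_k\wedge d(\partial_kv_*)=0$. For tangent vectors $X,X'$, we have
\begin{equation*}
D^2v_*(\nu,\cdot)=0,\qquad D^2v_*(X,X')=X\otimes X'+X'\otimes X-(X\cdot X')\,\nu\otimes\nu.
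\end{equation*}
The symmetric product of $P\partial_X\xi$ with $X'$ is thus equal to that of $P\partial_{X'}\xi$ with $X$. This forces $P\partial_X\xi=\mu X$ for a scalar $\mu$. It follows that $d(\xi-\mu\nu)=\beta\nu$ for a scalar $1$-form $\beta$. Differentiating and applying $P$, we get $\beta\wedge d\nu=0$. Therefore $\xi-\mu\nu$ is a constant vector $b$, and $h=c+b\cdot\nabla v_*$.

\step{Step 4. Decay for the compass.} Let $(\Theta_i)$ be a basis of $\mathcal S$; these functions are $0$-homogeneous. By Step 3, $h=\sum_if_i(t,r)\Theta_i$. We test the equation with $\varphi(t,r)\Theta_j$, where $\varphi$ vanishes near $r=0$. Testing the equation of $\Theta_i$ with $f_i\varphi\Theta_j$, we find
\begin{equation*}
\int A\nabla(f_i\Theta_i)\cdot\nabla(\varphi\Theta_j)=\int f_i'\varphi'A(\Theta_i\otimes\nu)\cdot(\Theta_j\otimes\nu)+f_i'\varphi\big[A\nabla\Theta_j\cdot(\Theta_i\otimes\nu)-A\nabla\Theta_i\cdot(\Theta_j\otimes\nu)\big].
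\end{equation*}
By the divergence theorem, each term in the bracket has integral $\int_{\mathbb B_r}A\nabla\Theta_i\cdot\nabla\Theta_j$ over $\partial\mathbb B_r$, so the bracket does not contribute. Hence $M_1\partial_tf=M_2\Delta_df$ for two constant symmetric positive definite matrices $M_1,M_2$. The origin is removable, since $f\in L^2H^1_{\rm loc}$ and points have zero capacity.

After diagonalization, $f$ is a vector of radial solutions of heat equations. Interior estimates give
\begin{equation}\label{eq:heat}
|f(t,r)-f(-\theta^2,0)|\leq C(\theta^2+r^2)\quad\text{for }r\leq1,\ t\in[-2\theta^2,-\theta^2].
\end{equation}
By~\eqref{eq:unif}, the contribution of $\{r\geq1\}$ to the norm $\|\cdot\|_\theta$ is exponentially small in $1/\theta$. This proves~\eqref{eq:limitdecay} with $S=\sum_if_i(-\theta^2,0)\Theta_i$.

\step{Step 5. Decay for the coin.} For the clock and the coin, Step 3 gives $h=f(t,r)+\phi(t,r)x$. Using test functions of the same form, we obtain
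\begin{equation*}
\partial_tf=\Delta_df,\qquad\partial_t\phi=\Delta_{d+2}\phi-r^{-2}U''\phi,
\end{equation*}
where $U''$ stands for $U''_{\rm cl}(\phi_*)$ or $2d+4$. The functions $f$ and $\phi x$ are orthogonal on spheres, and each of them solves~\eqref{eq:linear}. The term $f$ is handled by~\eqref{eq:heat}. For the coin, $\phi/r^2$ is a radial solution of the heat equation in $\R^{d+6}$ with locally finite energy. Thus $|\phi x|\leq Cr^3$ for $r\leq1$ and $t\in[-2\theta^2,-\theta^2]$, and~\eqref{eq:limitdecay} follows.

\step{Step 6. Decay for the clock.} We factor out the positive solution $\partial_t\phi_*=r^2/(r^2-t)^2$; a related removal of the symmetry mode is used in~\cite{GS}. Write $\phi=b\,\partial_t\phi_*$, and regard $b$ as a function of $s=-\ln(-t)$ and $\varrho=r/\sqrt{-t}$. Then
\begin{equation*}
\partial_sb=\mathfrak m^{-1}(\mathfrak mb')',\qquad\mathfrak m(\varrho):=Z^{-1}\varrho^{d+5}(1+\varrho^2)^{-4}e^{-\varrho^2/4},
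\end{equation*}
where $Z$ makes $\mathfrak m$ a probability density on $(0,\infty)$.

We show that this diffusion has a spectral gap larger than $1$, by the method of Chen and Wang~\cite{CW}. Let $p:=\varrho(1+\varrho^2)^\kappa$ with $\kappa\in(0,1)$, let $k:=-(\mathfrak mp)'/\mathfrak m$, and write $a:=(1+\varrho^2)^{-1}$ and $\beta:=\mathfrak m'/\mathfrak m$. We compute
\begin{equation*}
\frac{p''}p\leq6\kappa a,\qquad\beta'+\frac\beta\varrho=-1-16a^2,\qquad\beta\Big(\frac{p'}p-\frac1\varrho\Big)\leq(2d+11)\kappa a-\kappa.
\end{equation*}
Adding these relations gives, if $\kappa$ is small,
\begin{equation*}
\frac{k'}p\geq1+\kappa-(2d+17)\kappa a+16a^2\geq1+\kappa-\frac{(2d+17)^2\kappa^2}{64}=:\kappa_0>1.
\end{equation*}
We have $\int k\mathfrak m=0$ and $\int_\varrho^\infty k\mathfrak m=\mathfrak m(\varrho)p(\varrho)$. By the Cauchy--Schwarz inequality and Fubini's theorem,
\begin{equation*}
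\mathrm{Var}_{\mathfrak m}(b)\leq\iint_{\varrho_1<\varrho_2}\big(k(\varrho_2)-k(\varrho_1)\big)\Big(\int_{\varrho_1}^{\varrho_2}\frac{b'^2}{k'}\Big)\mathfrak m(\varrho_1)\mathfrak m(\varrho_2)=\int\frac{b'^2p}{k'}\,\mathfrak m\leq\kappa_0^{-1}\int b'^2\mathfrak m.
\end{equation*}
The mean $\bar b=\int b\,\mathfrak m$ is constant in time and bounded, and therefore $\mathrm{Var}_{\mathfrak m}(b)\leq Ce^{-2\kappa_0s}$. For the solution $g:=\phi x-\bar b\,\partial_ty_*$ of~\eqref{eq:linear}, this reads
\begin{equation*}
\ell^{-d-2}\int|g(-\ell^2)|^2e^{-r^2/(4\ell^2)}\leq C\ell^{4(\kappa_0-1)}.
\end{equation*}
It remains to change the weight. For every $\kappa'>0$ there is $C$ with $e^{-2\varrho}\leq\kappa'e^{-\varrho}+Ce^{-\varrho^2/4}$. We apply Lemma~\ref{lem:energy} and then choose $\kappa'$ small, to get
\begin{equation*}
\|g(-\ell^2/4)\|_{\ell/2}^2\leq C\|g(-\ell^2)\|^2_{\ell/2}\leq\tfrac12\|g(-\ell^2)\|_\ell^2+C\ell^{4(\kappa_0-1)}.
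\end{equation*}
Iterating from $\ell\in[1/2,1]$ gives $\|g(-\ell^2)\|_\ell\leq C\ell^c$ for $\ell\in[\theta,1]$. This proves~\eqref{eq:limitdecay}.

\step{Step 7. Conclusion.} After rescaling, the estimate~\eqref{eq:unif} gives, for any solution $h$ and any $S\in\mathcal S$,
\begin{equation*}
\|(h-S)(-\theta^2)\|_\theta^2\leq C\theta^{-2}\int_{-2\theta^2}^{-\theta^2}\|h-S\|_\theta^2,
\end{equation*}
with $C$ independent of $K$ and $\theta$. We combine this with Step 2 and~\eqref{eq:limitdecay}. There is $\theta_0$ such that, for all large $K$ and all solutions,
\begin{equation*}
\inf_{S\in\mathcal S}\|(h-S)(-\theta_0^2)\|_{\theta_0}\leq\tfrac12\|h(-1)\|_1.
\end{equation*}
By scale invariance, the same inequality holds with $\theta_0^j$ and $2^{-j}$ in place of $\theta_0$ and $1/2$. Given $\theta$, we choose $j$ with $\theta_0^{j+1}<2\theta\leq\theta_0^j$, and we use~\eqref{eq:unif} and~\eqref{eq:compare} between the times $-\theta_0^{2j}$ and $-\theta^2$. This proves the first assertion.

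For the second one, we apply the first to $t\mapsto h(-\theta^2+\tau(t+\theta^2))$. Its norm at time $-1$ is at most $C(\tau)\|h(-1)\|_1$ by Lemma~\ref{lem:energy}.
\end{proof}

From now on, $K$ is fixed so that Proposition~\ref{prop:stab} holds.

\section{Construction of the potential}\label{sec:potential}

\subsection{Truncation}

Let $q(F):=\frac{K'}2|F|^2$. We take $K'\geq\Lambda+2$ so large that $q-W\to\infty$ as $|F|\to\infty$, uniformly in $\nu$, for each of the four energies $W\in\{W^K,Y_{\rm cl},Y_0,Y_1\}$. We replace them by the regularized maxima
\begin{equation*}
\hat W:=\tfrac12\big(W+C_0+q+\Phi(W+C_0-q)\big).
\end{equation*}
Then $\hat W=q$ outside a compact set. Given $R_0$, we can choose $C_0$ such that $\hat W=W+C_0$ for $|F|\leq R_0$. We take $R_0$ larger than $1$ plus the bounds on $\nabla v_*$, $\nabla y_*$ and $\nabla w_+$.

The regularized maximum is convex and nondecreasing in its two arguments, and it commutes with adding the same quantity to both. Consequently $\hat W^K$ and $\hat Y_0$ are uniformly convex in $F$, and~\eqref{eq:convexY} holds for $\hat Y_{\rm cl}$, $\hat Y_0$, $\hat Y_1$ and $q$. In particular, each of these last four functions satisfies
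\begin{equation}\label{eq:monoY}
\big(D_F\hat Y(\nu,F+G)-D_F\hat Y(\nu,F)\big)\cdot G\geq|G|^2+\Lambda N_\nu(G).
\end{equation}

\begin{lemma}\label{lem:clockref}
If $R_0$ is large enough, $y_*$ is a reference solution for the flux $\ba_2(x,F):=D_F\hat Y_{\rm cl}(\nu,F)$ on every compact interval of $(-\infty,0)$.
\end{lemma}

\begin{proof}
In view of~\eqref{eq:monoY}, it suffices to prove that $(\ba_2(F_*+G)-\ba_2(F_*))\cdot G\geq|G|^2/8$ when $F_*=\nabla y_*$ and $r^2\leq\phi_1|t|$. One then interpolates between the two inequalities with a cutoff. For the flux $D_FY_{\rm cl}$, the inequality follows from~\eqref{eq:core} and $\psi_\nu(G)^2\leq|G|^2/2$. Now $\ba_2(F)$ is a convex combination of $D_FY_{\rm cl}(\nu,F)$ and $K'F$, and the second term only appears for $|F|\geq R_0$. In that case $(K'F-\ba_2(F_*))\cdot(F-F_*)\geq|F-F_*|^2$, provided $R_0$ is large.
\end{proof}

\subsection{Coupling the three blocks}

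We write $F=(F_1,F_2,F_3)\in\R^{m\times d}$ for the gradient of $(v,y,w)$, so that $m=d(d+1)/2+2d$. Let $\zeta_1(F_1)$ be a cutoff which is equal to $1$ on $\mathcal M$ and compactly supported in $\{\mathbf n\neq0\}$. Let $\zeta_2(F_2)$ be a compactly supported cutoff equal to $1$ for $|F_2|\leq R_0$. For $\tau\in(0,1/8)$, let $\Omega(\phi):=\omega((1-1/\phi)/\tau)$ if $\phi>1$, and $\Omega(\phi):=0$ otherwise. Writing $\hat\nu:=\mathbf n(F_1)/|\mathbf n(F_1)|$ and $\hat\Omega:=\Omega(\psi_{\hat\nu}(F_2))$, we define
\begin{align*}
W_1&:=\hat W^K(F_1),\\
W_2&:=q(F_2)+\zeta_1\big[\hat Y_{\rm cl}(\hat\nu,F_2)-q(F_2)\big],\\
W_3&:=q(F_3)+\zeta_1\zeta_2\big[(1-\hat\Omega)\hat Y_0(\hat\nu,F_3)+\hat\Omega\,\hat Y_1(\hat\nu,F_3)-q(F_3)\big].
\end{align*}
These functions do not depend on $(t,x)$. Each $W_i-q(F_i)$ is a smooth compactly supported function of $(F_1,\dots,F_i)$.

Let $\lambda\geq1$ and $p=(p_1,p_2,p_3):=(\lambda^3F_1,\lambda^2F_2,\lambda F_3)$. With a compactly supported cutoff $\zeta_3$ equal to $1$ near the origin, we set
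\begin{equation}\label{eq:V}
\begin{gathered}
V^\circ(p):=\lambda^6W_1+\lambda^4W_2+\lambda^2\tau^{-1}W_3,\qquad V^\infty(p):=q(p_1)+q(p_2)+\tau^{-1}q(p_3),\\
V(p):=V^\infty(p)+\zeta_3(\lambda^{-10}p)\big(V^\circ(p)-V^\infty(p)\big).
\end{gathered}
\end{equation}
The parameter $\lambda$ both lowers the effective temperature and weakens the influence of each block on the previous ones.

\begin{proposition}[Polyconvexity]\label{prop:poly}
For fixed $\tau$ and large $\lambda$, the potential $V$ satisfies Assumption~(P).
\end{proposition}

\begin{proof}
Clearly $V$ is smooth and equal to $V^\infty$ outside a compact set. Fix $p^0$. Let $\tilde V$ be obtained from $V$ by freezing at $p^0$ the factor $\zeta_3$, the variable $F_1$ in $W_2$, and the variables $F_1,F_2$ in $W_3$.

We have $|V^\circ-V^\infty|\leq C\lambda^6$ and $|D(V^\circ-V^\infty)|\leq C\lambda^3$. Moreover $D_{p_1}(\lambda^4W_2)$ and $D_{(p_1,p_2)}(\lambda^2W_3)$ are $C/\lambda$-Lipschitz functions of $p$. Hence $V-\tilde V$ differs from an affine function by at most $C\lambda^{-1}|p-p^0|^2$, uniformly in $p$ and $p^0$.

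The function $\tilde V$ is a sum of functions of $p_1$, of $p_2$ and of $p_3$. The first is uniformly convex. By~\eqref{eq:convexY} and Lemma~\ref{lem:N}(i), the other two become uniformly convex after a linear combination of minors is added. The convexity constants do not depend on $\lambda$ or $p^0$. For large $\lambda$, there is thus a linear combination $Q$ of minors, depending on $p^0$, such that
\begin{equation*}
V(p)\geq V(p^0)+DV(p^0)\cdot(p-p^0)+Q(p-p^0)+c|p-p^0|^2\quad\text{for all }p.
\end{equation*}
Therefore $V-c|\cdot|^2$ is a supremum of affine functions of $p$ and of its $2\times2$ minors.
\end{proof}

\section{Passing from one scale to the next}\label{sec:onestep}

This section is deterministic and does not involve $\lambda$. We say that $\bu=(v,y,w)$ is a \emph{$\sigma$-trajectory with forcing $k(t,x)$} if it is a $\sigma$-solution for the triangular flux
\begin{equation}\label{eq:tri}
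\big(D_{F_1}W_1,\ D_{F_2}W_2,\ \tau^{-1}(D_{F_3}W_3+k)\big).
\end{equation}
If no forcing is mentioned, then $k=0$. For $t<0$, we write $\bu_*:=(v_*,y_*,0)$. The three statements below appear in the order in which their constants are chosen.

\subsection{Growth of the coin}

Consider the two fluxes
\begin{equation*}
\bb(s,x,F):=(1-\omega)D_F\hat Y_0(\nu,F)+\omega D_F\hat Y_1(\nu,F),\qquad\bb_+(s,x,F):=D_F\hat Y_0(\nu,F)-\frac{\Gamma\omega}{d-1}P_\nu,
\end{equation*}
where $\omega=\omega(s/r^2)$. Their difference is bounded and supported in $\{s>0,\ r\leq\sqrt s\}$. By the choice of $\Gamma$,
\begin{equation}\label{eq:agree}
\bb(s,x,F)=\bb_+(s,x,F)\quad\text{if }|F-\nabla w_+(s,x)|<1.
\end{equation}
By~\eqref{eq:chi} and the uniform convexity of $\hat Y_0$, the function $w_+$ is a reference solution for $\bb_+$ on $[-1,1]$. By~\eqref{eq:agree} and~\eqref{eq:monoY}, it is also a reference solution for $\bb$ on $[1/8,1]$, with $\zeta=\Lambda\omega$.

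For $s_0>0$, let $\bb^{s_0}$ be equal to $\bb_+$ for $s\leq s_0$ and to $\bb$ for $s>s_0$. This flux describes a coin which is pushed towards $w_+$ until the time $s_0$ and then released. We define the \emph{defect} of $w$ at scale $\ell$ by
\begin{equation*}
\mathcal D(\ell):=\ell^{-d-2}\int_0^{\ell^2}\!\!\int_{\R^d}|\mathcal E|^2,\qquad\mathcal E:=(\bb^{s_0}-\bb_+)(s,x,\nabla^\ep w).
\end{equation*}

\begin{proposition}[Growth]\label{prop:growth}
There is $C_1$ such that, for every small enough $\delta_0>0$, there is $\gamma>0$ with the following property. Let $s_0\in(0,1/8]$, and let $w$ be a $\gamma$-solution for $\bb^{s_0}$ on $[-1,1]$ with $\|w(-1)\|_1\leq\gamma$. If $s_0=1/8$, or if $\mathcal D(1/2)\leq\delta_0^2$, then
\begin{equation*}
\mathcal D(1)\leq\delta_0^2\qquad\text{and}\qquad\sup_{[-1,1]}\|w-w_+\|_1\leq C_1\delta_0.
\end{equation*}
\end{proposition}

\begin{proof}
The function $w$ is a $\gamma$-solution for $\bb_++\mathcal E$. Proposition~\ref{prop:lin}(i) gives, for $s_1\in\{1/8,1\}$,
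\begin{equation}\label{eq:convexcoin}
\sup_{[-1,s_1]}\|w-w_+\|_1^2\leq C\int_0^{s_1}\!\!\int|\mathcal E|^2+o_\gamma(1).
\end{equation}
It is thus enough to bound $\mathcal D(1)$. By~\eqref{eq:agree}, $\mathcal E$ is bounded and vanishes where $|\nabla^\ep w-\nabla w_+|<1$. On $[1/8,1]$, $w$ is a $\gamma$-solution for $\bb$.

If $s_0=1/8$, then $\|(w-w_+)(1/8)\|_1=o_\gamma(1)$ by~\eqref{eq:convexcoin}. Proposition~\ref{prop:lin}(i) on $[1/8,1]$ and Chebyshev's inequality give $\mathcal D(1)=o_\gamma(1)$.

If $\mathcal D(1/2)\leq\delta_0^2$, then $\|(w-w_+)(1/8)\|_1\leq C\delta_0$ for small $\gamma$. We apply Proposition~\ref{prop:lin}(ii) on $[1/8,1]$ with $t'=1/4$ and obtain $\mathcal D(1)\leq2^{-d-2}\delta_0^2+C\kappa\delta_0^2$. We choose $\kappa$ with $C\kappa\leq1/2$, then $\delta_0$ small, and then $\gamma$.
\end{proof}

\subsection{The clock drives the coin}

We have no control on the clock near its singular point after the collapse. The small parameter $\tau$ makes the coin so fast that this region does not matter.

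\begin{proposition}[Transfer]\label{prop:transfer}
For every $\gamma>0$ there are $\tau\in(0,1/8)$ and $\sigma_0\in(0,\gamma)$ with the following property. If $\bu$ is a $\sigma_0$-trajectory on $[-\tau,\tau]$ with forcing $k$, and if $\|(\bu-\bu_*)(-\tau)\|_1\leq\sigma_0$, then $s\mapsto w(\tau s)$ is a $\gamma$-solution on $[-1,1]$ for the flux $\bb(s,x,F)+k(\tau s,x)$.
\end{proposition}

\begin{proof}
We write $\sigma$ for $\sigma_0$; it is chosen after $\tau$. Let
\begin{equation*}
H(t,x):=\sup_F\big|D_{F_3}W_3(\nabla^\ep v,\nabla^\ep y,F)-\bb(t/\tau,x,F)\big|.
\end{equation*}
It suffices to make $\tau^{-1}\int_{-\tau}^\tau\|H\|_1^2$ smaller than $\gamma^2/4$. The function $H$ is bounded independently of $\tau$. We can thus fix $r_0\in(0,1)$ such that the complement of $\mathcal A:=\{r_0\leq r\leq1/r_0\}$ contributes at most $\gamma^2/8$. Below, $C$ may depend on $r_0$ but not on $\tau$.

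For small $\tau$, the function $y_*$ is a smooth solution for the flux $\ba_2$ in $[-\tau,\tau]\times\{r\geq r_0/4\}$. In this region $D_{F_3}W_3(\nabla v_*,\nabla y_*,F)=\bb(t/\tau,x,F)$, because $1-1/\phi_*=t/r^2$. Therefore
\begin{equation}\label{eq:H}
H\leq C\tau^{-1}\big(|\nabla^\ep v-\nabla v_*|+|\nabla^\ep y-\nabla y_*|\big)\quad\text{on }[-\tau,\tau]\times\mathcal A.
\end{equation}
Proposition~\ref{prop:lin}(i) gives $\int_{-\tau}^\tau\|\nabla^\ep v-\nabla v_*\|_1^2=o_\sigma(1)$. Since $D_{F_2}W_2$ is Lipschitz in $F_1$, it follows that $y$ is an $o_\sigma(1)$-solution for $\ba_2$.

Let $\zeta$ be a cutoff equal to $0$ for $r\leq r_0/4$ and to $1$ for $r\geq r_0/2$. Set $\tilde y:=\zeta y_*$ and $\tilde\ba:=\zeta\ba_2+(1-\zeta)K'F$. The three functions
\begin{equation*}
\tilde\ba-\ba_2,\qquad\partial_t\tilde y-\nabla\cdot\tilde\ba(\nabla\tilde y),\qquad(\tilde y-y_*)(-\tau)
\end{equation*}
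are bounded by $C$ and vanish for $r\geq r_0/2$. Hence $y-z-S_\ep\tilde y$ solves~\eqref{eq:diff} with $\tilde\ba$ and $\tilde y$, up to a bounded flux error and a bounded source term, both supported in $\{r\leq3r_0/4\}$. By~\eqref{eq:monoY}, we may apply Lemma~\ref{lem:energy} with $L=\tau^{-1/2}$ and $\eta=\exp(-L\operatorname{dist}(x,\mathcal A))\leq Ce^{-r}$. We obtain
\begin{equation*}
\int_{-\tau}^\tau\!\int_{\mathcal A}|\nabla^\ep y-\nabla y_*|^2\leq Ce^{-r_0/(4\sqrt\tau)}+o_\sigma(1).
\end{equation*}
By~\eqref{eq:H}, the contribution of $\mathcal A$ is at most $C\tau^{-3}e^{-r_0/(4\sqrt\tau)}+o_\sigma(1)$. We choose $\tau$ small, and then $\sigma$.
\end{proof}

\subsection{Collapse}

We now fix $\tau$. Given thresholds $\delta_1,\delta_2,\delta_3\in(0,1)$, we say that a configuration $\bu$ is \emph{aligned at $(x_0,\ell)$} if $(\tilde v,\tilde y,\tilde w):=\ell^{-1}\bu(x_0+\ell\,\cdot)$ satisfies, after a constant is subtracted,
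\begin{equation*}
\|\tilde v-v_*\|_1<\delta_1,\qquad\|\tilde y-y_*(-1)\|_1<\delta_2,\qquad\|\tilde w\|_1<\delta_3.
\end{equation*}
Only $L^2$ norms enter this definition.

For $t<0$, the functions $v_*$, $y_*$ and $0$ are reference solutions for the fluxes
\begin{equation*}
\ba_1:=D\hat W^K,\qquad\ba_2,\qquad\ba_3:=\tau^{-1}D_F\hat Y_0(\nu,\cdot).
\end{equation*}
The second component of~\eqref{eq:tri} differs from $\ba_2$ by at most $C|F_1-\nabla v_*|$. When $k=0$, the third differs from $\ba_3$ by at most $C|F_1-\nabla v_*|+C|F_2-\nabla y_*|$. Let $\bu$ be a $\sigma$-trajectory on $[-1,t_1]$, with $t_1<0$, such that $\bu(-1)$ is aligned at $(0,1)$. We apply Proposition~\ref{prop:lin}(i) to the three blocks in turn. Up to a constant, and with $C=C(t_1)$, we get
\begin{equation}\label{eq:short}
\sup_{[-1,t_1]}\|\bu-\bu_*\|_1\leq C(\delta_1+\delta_2+\delta_3)+o_\sigma(1).
\end{equation}
The same argument shows that
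\begin{equation}\label{eq:hier}
y\text{ is a }(C\delta_1+o_\sigma(1))\text{-solution for }\ba_2,\qquad w\text{ is a }(C\delta_1+C\delta_2+o_\sigma(1))\text{-solution for }\ba_3.
\end{equation}

\begin{proposition}[Collapse]\label{prop:collapse}
There is $\theta\in(0,1/4)$ such that, for every $\varsigma\in(0,\theta^2/2)$, there are $\delta_1,\delta_2,\delta_3\in(0,\varsigma)$ for which the following holds when $\sigma$ is small enough. If $\bu$ is a $\sigma$-trajectory on $[-1,-\theta^2]$ and $\bu(-1)$ is aligned at $(0,1)$, then $\bu(-\theta^2)$ is aligned at some $(x',\ell')$ with
\begin{equation*}
|x'|+|\ell'^2-\theta^2|<\varsigma.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\kappa:=2^{-d-6}$, and choose $\theta$ with $\varpi(\theta)<\kappa$ in Proposition~\ref{prop:stab}. We choose $\delta_3$, $\delta_2$, $\delta_1$ and $\sigma$ in this order, each small in terms of the previous ones. By~\eqref{eq:hier}, Proposition~\ref{prop:lin}(ii) then applies to each block, with $\ell=2\theta$. We combine it with Proposition~\ref{prop:stab}. At time $-\theta^2$, and up to constants, we obtain
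\begin{equation*}
\|v-v_*-\delta_1b\cdot\nabla v_*\|_{2\theta}\leq2\kappa\delta_1,\qquad\|y-y_*-\delta_2b'\partial_ty_*\|_{2\theta}\leq2\kappa\delta_2,\qquad\|w\|_{2\theta}\leq2\kappa\delta_3.
\end{equation*}
Here $|b|+|b'|\leq C$, by~\eqref{eq:unif} and because the spaces $\mathcal S$ have finite dimension.

Set $x':=-\delta_1b$ and $\ell'^2:=\theta^2-\delta_2b'$. The bound $|D^2v_*|\leq C/r$ is locally square integrable, so Taylor's formula gives
\begin{gather*}
\|v_*(\cdot-x')-v_*-\delta_1b\cdot\nabla v_*\|_{2\theta}\leq C\delta_1^2\leq\kappa\delta_1,\\
\|y_*(-\ell'^2,\cdot-x')-(y_*+\delta_2b'\partial_ty_*)(-\theta^2)\|_{2\theta}\leq C(\delta_2^2+\delta_1)\leq\kappa\delta_2.
\end{gather*}
We have $|x'|+|\ell'^2-\theta^2|<\varsigma$, and in particular $\ell'\in[\theta/2,2\theta]$. By~\eqref{eq:compare}, passing from the norm $\|\cdot\|_{2\theta}$ to the norm at scale $\ell'$ centered at $x'$ costs a factor of at most $2^{d+3}$. Since $3\kappa\cdot2^{d+3}<1$, the configuration is aligned at $(x',\ell')$.
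\end{proof}

\section{Failure of the hydrodynamic limit}\label{sec:proof}

\subsection{Choice of the parameters}

Fix a test function $g_0(s,x)=\zeta(s,r)x$, smooth and compactly supported in $(0,1)\times\mathbb B_1$, with $\iint g_0\cdot w_+=2$. It is orthogonal to the constants. We choose successively:
\begin{itemize}
\item $\delta_0$ and $\gamma$ as in Proposition~\ref{prop:growth}, with $\delta_0$ small in terms of $C_1$ and $g_0$;
\item $\tau$ and $\sigma_0$ as in Proposition~\ref{prop:transfer};
\item $\theta$ as in Proposition~\ref{prop:collapse}, then a small $\varsigma$, the corresponding $\delta_1,\delta_2,\delta_3$, and a small $\sigma$;
\item a large $\lambda$, which fixes the potential~\eqref{eq:V}, then a large $L_0$ and a small $\rho_0$.
\end{itemize}
By Proposition~\ref{prop:poly}, $V$ satisfies Assumption~(P). We write the solution of~\eqref{eq:SDE} as
\begin{equation*}
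u^\ep=(\lambda^3v,\lambda^2y,\lambda w),\qquad\bu:=(v,y,w),
\end{equation*}
and we say that $u^\ep$ is aligned if $\bu$ is.

\subsection{The noise is small on every scale}

In the next lemma, we allow an additional drift $\tau^{-1}\nabla^\ep\cdot k$ in the equation for $w$. Here $k$ is an adapted field on $\T^\ep$ which is bounded by $\sup|\bb-\bb_+|$.

\begin{lemma}\label{lem:noise}
Let $t_0$ be a bounded stopping time, and let $(x_0,\ell)$ be measurable at time $t_0$, with $\ep/\sigma\leq\ell\leq1$. Assume that $\bu(t_0)$ is aligned at $(x_0,\ell)$. If $\lambda$ is large enough, then with conditional probability at least $1-C(\ep/\ell)^d$, the rescaling of $\bu$ at $(t_0+\ell^2,x_0,\ell)$ is a $\sigma$-trajectory on $[-1,1]$ with forcing $k$.
\end{lemma}

\begin{proof}
We work in the rescaled variables, in which the mesh is $\ep':=\ep/\ell$ and the period is at least $1$. Let $Z$ solve $dZ=\nabla^{\ep'}\cdot\nabla^{\ep'}Z\,dt+\sqrt2\,dB$ with $Z(-1)=0$. We can write $\|Z\|_1^2=\sum_x\eta_x|Z(x)|^2$, where the sum is over one period, $\sum_x\eta_x\leq C$ and $\eta_x\leq C\ep'^d$. It\^o's formula gives
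\begin{equation*}
d\|Z\|_1^2\leq\big(-\|\nabla^{\ep'}Z\|_1^2+C\|Z\|_1^2+C\big)dt+d\mathfrak M,\qquad d\langle\mathfrak M\rangle\leq C\ep'^d\|Z\|_1^2\,dt.
\end{equation*}
Hence $\E\|Z(t)\|_1^2\leq C$. By Doob's inequality, $\sup|\mathfrak M|\leq1$ with probability at least $1-C\ep'^d$. On this event,
\begin{equation*}
\sup_{[-1,1]}\|Z\|_1^2+\int_{-1}^1\|\nabla^{\ep'}Z\|_1^2\leq C.
\end{equation*}
Let $z:=(\lambda^{-3}Z_1,\lambda^{-2}Z_2,\lambda^{-1}Z_3)$. Then $\partial_t(\bu-z)=\nabla^{\ep'}\cdot(\mathbf A(\nabla^{\ep'}\bu)-\nabla^{\ep'}z)$, where
\begin{equation*}
\mathbf A:=\big(\lambda^{-3}D_{p_1}V,\ \lambda^{-2}D_{p_2}V,\ \lambda^{-1}D_{p_3}V+\tau^{-1}k\big).
\end{equation*}
By~\eqref{eq:V}, $\mathbf A(F)$ differs from $K'(F_1,F_2,\tau^{-1}F_3)$ by a quantity which is bounded uniformly in $\lambda$. Lemma~\ref{lem:energy} and the alignment thus give $\int_{-1}^1\|\nabla^{\ep'}\bu\|_1^2\leq C$. Again by~\eqref{eq:V}, $\mathbf A(F)$ differs from the flux~\eqref{eq:tri} by at most $C\lambda^{-1}(1+|F|)$. All the error terms of Definition~\ref{def:sol} are therefore of order $1/\lambda$.
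\end{proof}

\subsection{A macroscopic coin toss}

We denote by $\langle\cdot,\cdot\rangle$ the scalar product of $L^2((0,\infty)\times\T;\R^m)$.

\begin{proposition}\label{prop:toss}
There is $c_0>0$ with the following property. For each $\rho\leq\rho_0$, there is $g\in L^2((0,2\rho^2)\times\T;\R^m)$ such that, if $\ep\leq\rho/L_0$ and $f^\ep$ is aligned at $(0,\rho)$, then
\begin{equation*}
\PP\big[\langle u^\ep,g\rangle\geq1\big]\geq c_0\qquad\text{and}\qquad\PP\big[\langle u^\ep,g\rangle\leq-1\big]\geq c_0.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\bar\ell:=\rho/2$, and define $g$ by
\begin{equation}\label{eq:obs}
\langle u^\ep,g\rangle=\iint g_0(s,x)\cdot\bar\ell^{-1}w(\rho^2+\tau\bar\ell^2s,\bar\ell x)\,dx\,ds.
\end{equation}
We prove the first inequality. Since $\hat Y_0$ and $\hat Y_1$ are even in $F$, the second is obtained in the same way, with $-w_+$ in place of $w_+$.

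\step{Step 1. Following the collapse.} We define stopping times $s_j$, centers $x_j$ and scales $\ell_j$ such that $\bu(s_j)$ is aligned at $(x_j,\ell_j)$. The number $t_j:=s_j+\ell_j^2$ is the collapse time predicted at stage $j$. We start from $(s_1,x_1,\ell_1):=(0,0,\rho)$.

If $\ell_j\leq L_0\ep$, we stop, set $J:=j$, and say that the procedure succeeds. Otherwise we let $s_{j+1}:=t_j-\theta^2\ell_j^2$. We take for $(x_{j+1},\ell_{j+1})$ the first pair, in a fixed enumeration of the rational pairs, at which $\bu(s_{j+1})$ is aligned and for which
\begin{equation}\label{eq:drift}
\ell_j^{-1}|x_{j+1}-x_j|+\ell_j^{-2}|t_{j+1}-t_j|<\varsigma.
\end{equation}
These conditions are open, so the restriction to rational pairs is harmless. If there is no such pair, the procedure fails.

We have $\theta\ell_j/2\leq\ell_{j+1}\leq\ell_j/2$. In case of success we set $(t_*,x_*):=(t_J,x_J)$. Summing~\eqref{eq:drift} gives
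\begin{equation}\label{eq:centers}
|x_*-x_j|\leq2\varsigma\ell_j,\qquad|t_*-t_j|\leq2\varsigma\ell_j^2\qquad\text{for }j\leq J.
\end{equation}
Let $\ell_*$ be the number of the form $2^{-n}\bar\ell$ which lies in $(\ell_J/4,\ell_J/2]$.

\step{Step 2. A change of measure.} In case of success, let
\begin{equation*}
k_0(t,x):=\mathbf 1_{\{t_*\leq t\leq t_*+\tau\ell_*^2/8\}}\,(\bb_+-\bb)\Big(\frac{t-t_*}\tau,\ x-x_*,\ \nabla^\ep w(t,x)\Big).
\end{equation*}
Let $k$ be the field on $\T^\ep$ obtained by evaluating $k_0$ at the lattice points and periodizing. In case of failure, let $k:=0$. The field $k$ is adapted, because $(t_*,x_*,\ell_*)$ is known at the time $s_J<t_*$.

The drift $\lambda\tau^{-1}\nabla^\ep\cdot k$ is bounded by $C/\ep$. It acts on at most $CL_0^d$ sites, during a time at most $L_0^2\ep^2$. The sum over the sites of the time integral of its square is thus bounded by a constant $C_2$ which does not depend on $\ep$ or $\rho$. By Girsanov's theorem, there is a probability measure $\mathbb Q$ under which $u^\ep$ solves~\eqref{eq:SDE} with this drift added to the third block, and $\E[(d\mathbb Q/d\PP)^2]\leq e^{C_2}$. By the Cauchy--Schwarz inequality, $\PP[\mathcal G]\geq e^{-C_2}\mathbb Q[\mathcal G]^2$ for every event $\mathcal G$. It is therefore enough to prove that $\mathbb Q[\langle u^\ep,g\rangle\geq1]\geq1/2$.

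\step{Step 3. The good event.} Let $\mathcal G$ be the event that, for every stage $j$ which is reached, the rescaling $\bu_j$ of $\bu$ at $(t_j,x_j,\ell_j)$ is a $\sigma$-trajectory on $[-1,1]$ with forcing $k$. The scales $\ell_j$ decrease geometrically and are at least $\theta L_0\ep/2$. Lemma~\ref{lem:noise}, applied under $\mathbb Q$ at each time $s_j$, gives for large $L_0$
\begin{equation*}
\mathbb Q[\mathcal G^c]\leq C\,\E_{\mathbb Q}\Big[\sum_j(\ep/\ell_j)^d\Big]\leq CL_0^{-d}\leq\tfrac12.
\end{equation*}
The forcing vanishes as long as the procedure is running. By Proposition~\ref{prop:collapse}, the procedure thus succeeds on $\mathcal G$. We work on this event from now on.

\step{Step 4. Control of all the scales around $(t_*,x_*)$.} Let $\ell\in[\ell_*,\bar\ell]$, and let $\bu^\ell=(v^\ell,y^\ell,w^\ell)$ be the rescaling of $\bu$ at $(t_*,x_*,\ell)$. There is $j\leq J$ with $\ell\in[\theta\ell_j/4,\ell_j/2]$. By~\eqref{eq:compare} and~\eqref{eq:centers}, $\bu^\ell$ is a $C\sigma$-trajectory on $[-\tau,\tau]$ with forcing $k$.

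We replace $k$ by $k_0$. The gradient in $x$ of $\bb-\bb_+$ is at most $C/r$, and the other periodic copies of $k_0$ lie at a rescaled distance at least $1/\rho$. The replacement thus adds a flux error of size at most $C\ep/\ell+Ce^{-c/\rho}$.

In the variables of $\bu_j$, the time $t_*-\tau\ell^2$ belongs to $[-1,-\tau\theta^2/32]$, and the forcing vanishes on this interval. Both facts follow from~\eqref{eq:centers} when $\varsigma$ is small. We apply~\eqref{eq:short} to $\bu_j$ on this interval, where a shift of the center by $2\varsigma$ changes $\bu_*$ by $O(\varsigma)$. Up to a constant, we obtain
\begin{equation*}
\|(\bu^\ell-\bu_*)(-\tau)\|_1\leq C\varsigma+o_\sigma(1).
\end{equation*}
The constants $C$ in this step depend on $\tau$ and $\theta$, but not on the parameters chosen after them.

If $\varsigma,\sigma,\rho_0$ are small and $L_0$ is large, Proposition~\ref{prop:transfer} therefore applies. The function $s\mapsto w^\ell(\tau s)$ is a $\gamma$-solution on $[-1,1]$ for $\bb^{s_0}$, with $s_0=\ell_*^2/(8\ell^2)$. Up to a constant, its norm at time $-1$ is at most $\gamma$.

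\step{Step 5. Back to the macroscopic scale.} We apply Proposition~\ref{prop:growth} at the scales $\ell=\ell_*,2\ell_*,\dots,\bar\ell$. At the first one, $s_0=1/8$. At each of the following ones, the defect $\mathcal D(1/2)$ is the defect $\mathcal D(1)$ of the previous scale. By induction, up to a constant,
\begin{equation*}
\sup_{s\in[-1,1]}\|w^{\bar\ell}(\tau s)-w_+(s)\|_1\leq C_1\delta_0.
\end{equation*}
By~\eqref{eq:centers} with $j=1$, the observable~\eqref{eq:obs} is the integral of $w^{\bar\ell}(\tau s,x)$ against a translate of $g_0$ by $O(\varsigma/\tau)$. Hence $|\langle u^\ep,g\rangle-2|\leq C(g_0)(C_1\delta_0+\varsigma/\tau)\leq1$ on $\mathcal G$. This proves the proposition with $c_0:=e^{-C_2}/4$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a nonempty open set $\mathcal U\subseteq L^2(\T;\R^m)$ \emph{$(T,\alpha)$-random} if there are $\delta,\ep_0>0$ such that
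\begin{equation*}
\PP\big[\|u^\ep-\bar u\|_{L^2((0,T)\times\T)}\leq\delta\big]\leq\alpha
\end{equation*}
for all $\ep\leq\ep_0$, all $f^\ep\in\mathcal U$ and all $\bar u$. Let $(H_\alpha)$ be the statement that, for every $T>0$, every nonempty open set contains a $(T,\alpha)$-random set. If $(H_\alpha)$ holds, we can take for $\mathcal O_{T,\alpha}$ the union of all the $(T,\alpha)$-random sets. The statement $(H_1)$ is trivial. It is thus enough to prove that $(H_\alpha)$ implies $(H_{(1-c_0/2)\alpha})$.

\step{Step 1. Aligned profiles are dense.} Let $\mathbf f$ be a smooth profile, written in the normalized variables $(v,y,w)$. Let $\zeta_R$ be a cutoff equal to $1$ on $\mathbb B_R$ and supported in $\mathbb B_{2R}$, with $R$ small. For $\rho<R$, consider the periodic profile which is given on the unit cell centered at $0$ by
\begin{equation*}
\mathbf f_{R,\rho}:=\zeta_R\,\bu_*(-\rho^2)+(1-\zeta_R)\mathbf f.
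\end{equation*}
It converges to $\mathbf f$ in $L^2(\T)$ as $R\to0$, uniformly in $\rho$. For fixed $R$, we have $\|\mathbf f_{R,\rho}-\bu_*(-\rho^2)\|_\rho^2\leq C\rho^{-d-2}e^{-R/(2\rho)}$, so the profile is aligned at $(0,\rho)$ for all small $\rho$. Moreover, being aligned at $(0,\rho)$ is an open condition in $L^2(\T)$. Every nonempty open set therefore contains, for arbitrarily small $\rho$, a nonempty open set of profiles aligned at $(0,\rho)$.

\step{Step 2. Continuity at time zero.} Let $f$ be smooth. Since $DV-DV^\infty$ is bounded, we have $DV(p)\cdot(p-\nabla^\ep f)\geq-C(f)$ for all $p$. It\^o's formula gives
\begin{equation}\label{eq:cont}
\E\|u^\ep(t)-f\|_{L^2(\T)}^2\leq\|f^\ep-f\|^2_{L^2(\T)}+C(f)\,t.
\end{equation}

\step{Step 3. Adding one more coin.} Assume $(H_\alpha)$, and fix $T$ and a nonempty open set. It contains a $(T/2,\alpha)$-random set $\mathcal U$. By~\eqref{eq:cont}, applied with a smooth $f\in\mathcal U$, there are $t_0\in(0,T/2)$ and a ball $\mathcal U'\subseteq\mathcal U$ such that
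\begin{equation*}
\PP[u^\ep(t_0)\notin\mathcal U]\leq c_0\alpha/2\quad\text{whenever }f^\ep\in\mathcal U'.
\end{equation*}
By Step 1, $\mathcal U'$ contains a nonempty open set $\mathcal U''$ of profiles aligned at $(0,\rho)$, for some $\rho\leq\rho_0$ with $2\rho^2<t_0$. Let $g$ be given by Proposition~\ref{prop:toss}, and decrease the number $\delta$ attached to $\mathcal U$ so that $\delta\|g\|_{L^2}<1$.

Let $f^\ep\in\mathcal U''$ with $\ep$ small, and let $\bar u$ be arbitrary. The event that $u^\ep$ is $\delta$-close to $\bar u$ on $(0,t_0)$ excludes one of the two events of Proposition~\ref{prop:toss}. Its probability is thus at most $1-c_0$. By the Markov property, on the event $\{u^\ep(t_0)\in\mathcal U\}$, the conditional probability that $u^\ep$ is $\delta$-close to $\bar u$ on $(t_0,t_0+T/2)$ is at most $\alpha$. Hence
\begin{equation*}
\PP\big[\|u^\ep-\bar u\|_{L^2((0,T)\times\T)}\leq\delta\big]\leq(1-c_0)\alpha+c_0\alpha/2.
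\end{equation*}
The set $\mathcal U''$ is therefore $(T,(1-c_0/2)\alpha)$-random, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Since $DV(p)\cdot p\geq c|p|^2-C$, It\^o's formula gives $\E\int_0^T\|\nabla^\ep u^\ep\|_{L^2(\T)}^2\leq C$. The part of $u^\ep(t)$ carried by the frequencies larger than $n$ has norm at most $C(n^{-1}+\ep)\|\nabla^\ep u^\ep(t)\|_{L^2(\T)}$. By~\eqref{eq:SDE}, each Fourier coefficient of $u^\ep$ is the sum of a process which is bounded in $L^2(\PP;H^1(0,T))$ and of a martingale of variance $O(\ep^d)$. These facts imply tightness.

Let $f\in\bigcap_{n\geq1}\mathcal O_{T,1/n}$, which is a dense $G_\delta$ set by Baire's theorem. By~\eqref{eq:main} and the portmanteau theorem for open balls, any limit law gives mass at most $1/n$ to each point, for every $n$.
\end{proof}

\end{document}
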